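# A non-flat complete stable anisotropic minimal surface in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth, even, uniformly elliptic integrand $\Phi$ on $\mathbb R^3$ and a complete stable $\Phi$-minimal immersion of the plane that is not flat. The surface has bounded curvature and exponential area growth, and it persists under small perturbations of $\Phi$. This settles the stable anisotropic Bernstein problem for general integrands in the one remaining dimension. It also shows, in every dimension, that stability does not imply volume bounds.

## 1. Introduction

An *elliptic integrand* on $\mathbb R^{n+1}$ is a positively one-homogeneous function $\Phi$, smooth and positive away from $0$, such that $A(\nu)=D^2\Phi(\nu)|_{\nu^\perp}$ is positive definite for every unit vector $\nu$. A two-sided immersion with normal $\nu$ and shape operator $S=\nabla\nu$ is *$\Phi$-minimal* if it is critical for $\int\Phi(\nu)$, that is, if $\operatorname{tr}(AS)=0$. It is *stable* if
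$$\mathcal Q(f)=\int A(\nabla f,\nabla f)-\operatorname{tr}(AS^2)f^2\ \ge 0\qquad\text{for all } f\in C_c^\infty .$$

Two basic questions about a complete, two-sided, stable $\Phi$-minimal immersion are recorded by Chodosh and Li [CL, Questions 1 and 2].

* **(Q1)** Is it a hyperplane?
* **(Q2)** Do its intrinsic balls satisfy $\operatorname{Vol}(B_\rho)\le C\rho^n$?

These questions matter because anisotropic energies have no monotonicity formula, while Allard's estimate for stable hypersurfaces [A] assumes an area bound. De Philippis, De Rosa and Li [DDL] had to extract such a bound from the special structure of one-parameter sweepouts. The multiparameter theory of De Rosa and Halavati [DH] uses a positive answer to (Q1) and is restricted to integrands close to area.

**Previously known results.** For $n=2$, the answer to (Q1) is yes in each of these cases:

* for area (do Carmo–Peng [dCP], Fischer-Colbrie–Schoen [FS], Pogorelov [P]);
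* for entire graphs (Jenkins [J]);
* under quadratic area growth (White [W]);
* for $\Phi$ close to area in $C^2$ (Lin [L]; see also Colding–Minicozzi [CM]).

For $n=3,4,5$ the answer is yes when $\Phi$ is $C^4$-close to area [CL, LX]. For general $\Phi$ and $n\ge3$ there are non-flat minimizers (Morgan [M], Mooney–Yang [MY]), but these have Euclidean volume growth. So for general $\Phi$, (Q1) was open exactly for $n=2$, and no counterexample to (Q2) was known in any dimension.

**Theorem.** *There are an even elliptic integrand $\Phi$ on $\mathbb R^3$ and a complete, non-flat $\Phi$-minimal immersion $X:\mathbb R^2\to\mathbb R^3$ with bounded curvature such that, for some $c>0$,*
$$\mathcal Q(f)\ge c\int |\nabla f|^2+f^2\qquad\text{for all }f\in C^\infty_c. \tag{1.1}$$
*Every elliptic integrand sufficiently close to $\Phi$ in $C^5(S^2)$ also admits such an immersion. In particular, the integrand can be taken real analytic.*

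**Corollary.** *For this $\Phi$ there are stable $\Phi$-minimal geodesic discs of radius one with arbitrarily large area and arbitrarily large curvature at the centre. For every $n\ge2$ there is an even elliptic integrand on $\mathbb R^{n+1}$ admitting a complete, two-sided, stable anisotropic minimal immersion of exponential volume growth.*

*Proof.* Test (1.1) with a cutoff between $B_\rho$ and $B_{\rho+1}$. This gives $|B_{\rho+1}|\ge(1+c')|B_\rho|$. Geodesic balls are discs because $\det S\le0$. Rescaling large balls about a non-flat point proves the first claim.

For the second, take $2\epsilon<\min_{S^2}\Phi$. On $\mathbb R^3\times\mathbb R^{n-2}$, form a smooth, convex, monotone, one-homogeneous regularized maximum of $(\Phi(\nu)^2+|\nu'|^2)^{1/2}$ and $(\epsilon^2|\nu|^2+4|\nu'|^2)^{1/2}$. Choose it equal to the first function near $\nu'=0$ and to the second near $\nu=0$. It is an elliptic integrand, and its Hessian at $\nu'=0$ is $D^2\Phi\oplus\Phi^{-1}\mathrm{Id}$. Hence $X\times\mathbb R^{n-2}$ is critical, and it is stable by Fubini's theorem. ∎

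The surfaces are immersed, as in (Q1) and (Q2). We do not settle the corresponding questions for embedded or properly immersed surfaces.

**Idea of the proof.** Voss's minimal surface (see [O]) is complete, and its Gauss map covers the sphere minus four points. We choose $\Phi$ near the $\ell^\infty$ norm, with almost conical points at the vertices of a tetrahedron and their antipodes. The anisotropic Voss surface is then stable once its ends are held fixed.

We bend its simply connected *core* so that the boundary lines follow circles of a large radius $R$. We replace each end by an almost flat *face*, modelled on the universal cover of the plane minus a lattice of discs of radius $R$. Cores and faces are glued along a tree.

A face is nonamenable, so moving its boundary costs Dirichlet energy of order $1/R$ per unit length. The almost conical points multiply this cost by $R^2$, and this holds the ends fixed. They also decouple the linearized problems on cores and faces, which makes the gluing possible.

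**Conventions.** The parameter $R$ is large, and
$$\delta=R^{-2},\qquad\delta_-=e^{-4}\delta,\qquad\gamma=\tfrac14 .$$
Constants $c,C>0$ are independent of $R$ unless stated otherwise. Hölder norms on noncompact surfaces are suprema of the norms on balls of a fixed radius.

## 2. Preliminaries

### Support functions

Let $h$ be a function on a covering of an open subset of $S^2$, extended one-homogeneously. Put $X_h=Dh$ and $B_h=dX_h=\nabla^2h+h\,\mathrm{Id}$. Adding a linear function to $h$ translates $X_h$. With $A^c=(\operatorname{tr}A)\mathrm{Id}-A$, set
$$Lh=\operatorname{tr}(A^cB_h)=\operatorname{div}(A^c\nabla h)+(\operatorname{tr}A)h,\qquad q_\Phi(f)=\int A^c(\nabla f,\nabla f)-(\operatorname{tr}A)f^2 .$$
This is Hilbert's operator from Brunn–Minkowski theory. It is linear in $\Phi$.

Suppose that $Lh=0$. Then $\det B_h\le-c|B_h|^2$, where $c$ depends on the ratio of the eigenvalues of $A$. Wherever $B_h\ne0$, the map $X_h$ is therefore an immersion with Gauss map $\nu$ and $S=B_h^{-1}$. It is $\Phi$-minimal because $\operatorname{tr}(AS)=Lh/\det B_h$. The Cayley–Hamilton theorem for $AS$ gives $SAS=|\det S|A^c$. Hence $\mathcal Q=q_\Phi$ in this parametrization.

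### Charts

Given $p\in S^2$, fix an oriented orthonormal frame with third vector $p$. Write $\nu=(x,1)/\sqrt{1+r^2}$, where $x=re^{i\theta}\in\mathbb C$. The *cap of radius $s$* about $p$ is $\{r<s\}$.

Put $\hat h=h/(\nu\cdot p)$. Linear functions become affine functions of $x$, and $X_h=(\nabla\hat h,\hat h-x\cdot\nabla\hat h)$. Let $Z_h=2\,\partial\hat h/\partial x=\overline{\nabla\hat h}$. With $\alpha=\hat h_r$ and $v=\hat h/r$,
$$Z_h=e^{-i\theta}(\alpha-iv_\theta),\qquad e^{i\theta}\partial_\theta Z_h=(\alpha-v)_\theta-i(\alpha+v_{\theta\theta}). \tag{2.1}$$

We have $(\nu\cdot p)Lh\,d\mathrm{vol}=(\operatorname{cof}D^2\hat\Phi:D^2\hat h)\,dx_1dx_2$. For a function $e$, define $e^\sharp$ by $(\nu\cdot p)e\,d\mathrm{vol}=e^\sharp\,dr\,d\theta$. If $\hat\Phi$ is radial with derivative $\sigma(r)$, and $t=\arctan r$ is the distance from $p$, then
$$(Lh)^\sharp=\mathcal L\hat h:=(\sigma\hat h_r)_r+\frac{\sigma'}r\hat h_{\theta\theta},\qquad A^c(\partial_t,\partial_t)=\frac{\sigma}{\sin t}. \tag{2.2}$$

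### Zeros

Let $Lh=0$ on a connected set, with $B_h\not\equiv0$. At a zero of $B_h$, subtract a linear function so that $\hat h$ vanishes to order $m\ge3$. By unique continuation $m$ is finite. The leading Taylor polynomial is harmonic after a linear change of variables.

So the zero is isolated, and the line field of positive eigendirections of $B_h$ has index $1-m/2<0$ there. For any nonvanishing vector field $Y$, the field $B_hY$ has index $2-m<0$. Comparing winding numbers gives the following.

**Rouché principle.** *Let $h,h'$ be solutions on a closed topological disc, and let $B_{h'}$ and $Y$ have no zeros there. If $|(B_h-B_{h'})Y|<|B_{h'}Y|$ on the boundary, then $B_h$ has no zeros.*

On a polar rectangle we may use $\partial_\theta Z_h$, the conjugate of $D^2\hat h\,\partial_\theta$, in place of $B_hY$.

### Nonamenable coverings

The next lemma is the "Ponzi scheme" of Block and Weinberger [BW].

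**Lemma 1.** *Let $N$ be a compact connected oriented surface with nonempty boundary and nonabelian fundamental group. Let $\widetilde N$ be its universal cover.*

*(a) Let $U\subset\operatorname{int}N$ be open and connected, with $\pi_1U\to\pi_1N$ onto, and let $K\subset U$ be compact. Every bounded $2$-form $\omega$ on $\widetilde N$ supported over $K$ equals $d\beta$, with $\beta$ supported over a fixed compact subset of $U$. The map $\omega\mapsto\beta$ is linear and bounded in each $C^m$ and $C^{m,\gamma}$. The bounds depend only on $K$ and the covering of $U$.*

*(b) For compactly supported $f$, not necessarily zero on the boundary,*
$$\int_{\widetilde N}f^2+\int_{\partial\widetilde N}f^2\le C\int_{\widetilde N}|\nabla f|^2.$$

*Proof.* (a) The preimage $\widetilde U$ is connected. Fix a bump form $\omega_0$ in $\widetilde U$ with integral one. A lifted finite partition of unity and the compactly supported Poincaré lemma reduce us to $\omega=\sum_{\tau\in\pi_1N}c_\tau\,\tau\omega_0$ with bounded $c_\tau$.

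The group $\pi_1N$ is free of rank at least two. Root its Cayley tree. Let each vertex $\tau$ divide equally among its children the sum of $c_\tau$ and the amount received from its parent. This flow is bounded by $\sup|c_\tau|$ and has divergence $c_\tau$. For each generator $s$, choose $\beta_s$ compactly supported in $\widetilde U$ with $d\beta_s=\omega_0-s\omega_0$. Sum the translates of the $\beta_s$, weighted by the flow.

(b) Near $\partial N$ the area form has a primitive vanishing on $\partial N$. Cutting it off and applying (a), we get a bounded primitive $\beta$ on $\widetilde N$ that vanishes on the boundary. Then $\int f^2=-\int2f\,df\wedge\beta\le C\|f\|_2\|\nabla f\|_2$. The local trace inequality bounds the boundary term. ∎

## 3. The integrand

Let $\mathcal P=\{p_1,\dots,p_4\}$ consist of the vectors $(\pm1,\pm1,\pm1)/\sqrt3$ with an even number of minus signs. Choose a smooth even convex function $G_\delta$ such that $G_\delta'$ is concave on $[0,\infty)$ and
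$$G_\delta'(r)=(1-\delta)r/\delta\quad(0\le r\le\delta),\qquad G_\delta(r)=r\quad(r\ge2\delta).$$
In geodesic polar coordinates about $p_j$, put $I_j(f)=\int_0^{2\pi}\!\int_0^{\pi/4}f_t^2\,dt\,d\theta$. There is no factor $\sin t$ in this integral. Let $I=\sum_jI_j$.

**Lemma 2.** *There are $r_1,M,\Lambda,c>0$ and, for all small $\delta$, an even elliptic integrand $\Phi=\Phi_\delta$, invariant under the rotations preserving $\mathcal P$, with the following properties.*

1. *Outside the eight caps of radius $2\delta$ about $\pm\mathcal P$, it equals a function independent of $\delta$.*
2. *The eight caps of radius $3r_1$ are disjoint. On them $\hat\Phi$ is radial, with $\sigma=\Lambda r+MG_\delta'(r)$.*
3. *If $f$ vanishes on the four caps of radius $\delta_-$ about $\mathcal P$, then*
$$q_\Phi(f)\ge c\big(\|f\|_{H^1(S^2)}^2+I(f)\big). \tag{3.1}$$

*Proof.* Let $\Gamma\subset S^2$ be the radial projection of the edges of the cube. The distributional Hessian of $\|\cdot\|_\infty$ is concentrated on the cone over $\Gamma$, where the gradient has a jump of length $\sqrt2$. Thus
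$$q_{\|\cdot\|_\infty}(f)=\sqrt2\int_\Gamma(f'^2-f^2).$$
Such graph forms for polytopes are used in [SvH].

Each edge has one endpoint in $\mathcal P$ and length $\arccos\frac13<\frac\pi2$. Its first Dirichlet–Neumann eigenvalue therefore exceeds $1$. Each component of $S^2\setminus\Gamma$ is compactly contained in a hemisphere, so its first Dirichlet eigenvalue exceeds $2$. It follows that, for every rotation $O$ and every $f$,
$$\int_{O\Gamma}(f'^2-f^2)\ge c\int_{O\Gamma}f^2-C\sum_jf(Op_j)^2,$$
$$q_{|\cdot|}(f)=\int_{S^2}(|\nabla f|^2-2f^2)\ge c\|f\|_{H^1}^2-C\int_{O\Gamma}f^2.$$

Let $\Phi^0$ be the average of $\|O^{-1}\cdot\|_\infty$ against a smooth conjugation-invariant probability density on $SO(3)$, supported on rotations of angle at most $s$. Then $\Phi^0$ is smooth and convex and has the symmetries of the cube. The law of $Op_j$ is rotationally symmetric about $p_j$ and supported in $\{t\le s\}$.

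Now let $f$ be as in item 3. Since $f(p_j)=0$, the Cauchy–Schwarz inequality along meridians bounds the average of $f(Op_j)^2$ by $sI_j(f)$. Hence, for a small $\epsilon$, the elliptic integrand $\Phi^1=\Phi^0+\epsilon|\cdot|$ satisfies
$$q_{\Phi^1}(f)\ge c\|f\|_{H^1}^2-CsI(f),$$
with $\epsilon,c,C$ independent of $s$.

Next set
$$\Psi_j(\nu)=|\nu\cdot p_j|\,G_\delta\big(|\nu\times p_j|/|\nu\cdot p_j|\big).$$
This function is smooth off $0$, convex and even. It equals $|\nu\times p_j|$ outside the caps of radius $2\delta$ about $\pm p_j$. Since $G_\delta''\le G_\delta'/r\le1/r$, its Hessian on $S^2$ is at most $C/\sin t$, which lies in $L^{3/2}$. Also $G_\delta'\ge e^{-4}/2$ for $r\ge\delta_-$. By (2.2) and the embedding $H^1\subset L^6$,
$$q_{\Psi_j}(f)\ge cI_j(f)-C\|f\|_{H^1}^2 .$$
Choose first $M$ and then $s$ small. Then $\Phi^1+M\sum_j\Psi_j$ satisfies (3.1).

Near $\pm p_j$, the function $\Phi^1+M\sum_{i\ne j}\Psi_i$ is smooth, independent of $\delta$, and invariant under a rotation of order three. Its quadratic Taylor polynomial in the chart is therefore $c_0+\Lambda r^2/2$, with $\Lambda>0$. Replace the function by this polynomial on $r\le3r_1$, using a radial cutoff supported in $r<6r_1$. The change is $O(r_1)$ in $C^2$. For small $r_1$ it preserves ellipticity, the symmetries and (3.1). ∎

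From now on $\Phi=\Phi_\delta$. We record that
$$c\le\sigma\le C\ \text{ on }[\delta_-,3r_1],\qquad \sigma(r)-\sigma(\delta)\le Cr\ \text{ for }r\ge\delta. \tag{3.2}$$

Near $p_j$ we write
$$x=\delta g,\qquad g=e^{i\zeta},\qquad\zeta=\theta+iy,\qquad y=\log(\delta/r).$$
Away from the caps about $\mathcal P$ we regard $y$ as negative. For $y\ge0$ the function $\hat\Phi$ is a radial quadratic. So $Lh=0$ means there that $\hat h$ is harmonic, or equivalently that $Z_h$ is holomorphic.

More generally, let $Z,g$ be complex functions on a surface, with $Z$ a local diffeomorphism, $|g|\le1$ and $dZ\wedge dg=0$. Then $g$ is locally a holomorphic function of $Z$. In the frame at $p_j$, the closed form
$$dX=\big(d\bar Z,\,-\delta\operatorname{Re}(g\,dZ)\big) \tag{3.3}$$
locally defines the graph of a harmonic function of slope at most $\delta$. This graph is $\Phi$-minimal, with normal parallel to $(\delta g,1)$. For $Z=Z_h$ and $g=e^{i\zeta}$, the form (3.3) equals $dX_h$.

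## 4. The Dirichlet problem on a core

Let $K_s$ be the complement in $S^2$ of the eight caps of radius $s$ about $\pm\mathcal P$. Let $N$ be the complement of the four caps of radius $\delta_-$ about $\mathcal P$. Its universal cover $\Omega$ is called a *core*.

A *collar of type $j$* is a component of the preimage of the annulus $\{\delta_-\le r\le r_1\}$ about $p_j$. It is a strip with $\theta\in\mathbb R$, and it meets $\partial\Omega$ in the line $y=4$. A *disc* of $\Omega$ is a lift of a cap of radius $r_1$ about a point of $-\mathcal P$.

Put $\mu(r)=\sigma'(r)\big(R^{-1}+\frac\delta r\mathbf 1_{r\ge\delta}\big)$. Then
$$\int_{\delta_-}^{r_1}\mu\,dr\le C/R+M\delta+\Lambda\delta\log(r_1/\delta)\le C/R. \tag{4.1}$$
We say that a function $e$ on $\Omega$ has *size at most $\lambda$* if

* $e=0$ on the discs;
* $\|e\|_{C^3}\le\lambda/R$ over $K_{r_1/2}$;
* $|\partial_\theta^me^\sharp|\le\lambda\mu$ on the collars, for $m\le3$.

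**Lemma 3.** *There is a linear solution operator $e\mapsto h$ for $Lh=e$, $h|_{\partial\Omega}=0$. It commutes with deck transformations and takes bounded functions to bounded functions. If $e$ has size at most $\lambda$, then $\|h\|_{C^3}\le C\lambda/R$ over $K_{r_1}$, and on the collars*
$$\frac1r\sum_{m\le3}|\partial_\theta^m\hat h|+|\hat h_r|+|\hat h_{r\theta}|\le C\lambda/R. \tag{4.2}$$
*In particular $|Z_h|+|\partial_\theta Z_h|\le C\lambda/R$ there.*

*Proof.* By (3.1), the operator $-L$ on $N$ has positive first Dirichlet eigenvalue. So for bounded $\bar e\ge0$ with $\bar e\not\equiv0$, the solution of $-Lb=\bar e$, $b|_{\partial N}=0$, is positive in the interior. Its lift is a barrier on any exhaustion of $\Omega$. The minimal Green's operator of $\Omega$ therefore exists, and $|e|\le\lambda\bar e$ implies $|h|\le\lambda b$. Taking $\bar e=1$ proves the first assertions.

Now take $\bar e=1/R$ on $K_{r_1}$, $\bar e^\sharp=\mu$ on the four annuli, and $\bar e=0$ elsewhere. On each circle in an annulus, $\int\hat b\,d\theta\le CI(b)^{1/2}$. Thus (3.1) and (4.1) give
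$$q_\Phi(b)=\int\bar e\,b\le CR^{-1}q_\Phi(b)^{1/2}.$$
Hence $\|b\|_{H^1}\le C/R$. On $K_{r_1/2}$ the operator is independent of $R$, and $\bar e\le C/R$. Interior estimates give $b\le C/R$ on $K_{2r_1/3}$, and then the $C^3$ bound for $h$.

On a collar, use the barrier
$$b_0(r)=\int_{\delta_-}^r\frac1{\sigma(s)}\Big(\frac1R+\int_s^{r_1}\mu\Big)ds .$$
It satisfies $\mathcal Lb_0=-\mu$, $b_0\le Cr/R$ and $b_0(r_1)\ge c/R$. The maximum principle for bounded functions on a strip gives $|\hat h|\le C\lambda b_0$. Since $\mathcal L$ commutes with translations in $\theta$, the same argument applies to difference quotients in $\theta$ of order at most three.

Finally, integrate $(\sigma\hat h_r)_r=e^\sharp-\sigma'\hat h_{\theta\theta}/r$ and its $\theta$-derivative inward from $r_1$. With (3.2) and (4.1), this bounds $\hat h_r$ and $\hat h_{r\theta}$. ∎

## 5. Anisotropic Voss surfaces

Define $n(r)$ by $n(\delta)=0$ and $n'=2(\sigma r^2)^{-1}\int_0^rs\,\sigma'(s)\,ds$. Then $n=-y$ for $r\le\delta$, and $0<rn'\le2$. For $r\ge\delta$ we have $n'\le C(1+\delta/r^2)$, so $|n|\le C$ on $[\delta_-,3r_1]$.

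Direct computation gives $\mathcal L(x\theta)=2i\sigma'e^{i\theta}$ and $\mathcal L(xn)=r^{-1}(\sigma r^2n')'e^{i\theta}=2\sigma'e^{i\theta}$. Hence, for $a\in\mathbb C$,
$$\ell_a=\operatorname{Re}\big(ax(\theta-in)\big)$$
is a multivalued solution of $\mathcal L\ell_a=0$.

Let $\mathcal V$ be the space of solutions of $Lh=0$ on the universal cover of $S^2\setminus\mathcal P$, modulo linear functions, with two properties. First, $B_h$ descends to $S^2\setminus\mathcal P$. Second, near each $p_j$ the function $\hat h-\ell_{a_j}$ is smooth in $x$, for some $a_j\in\mathbb C$. For $w\in\mathcal V$ we write $h_w$, $B_w$, $Z_w$ and $a_j(w)$.

**Lemma 4.** *(a) The space $\mathcal V$ has dimension two, and $B_w$ has no zeros if $w\ne0$. There is an inner product on $\mathcal V$ for which every $a_j:\mathcal V\to\mathbb C$ is an isometry.*

*For $|w|=1$ and small $\delta$, the following also hold.*

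*(b) For each fixed $s>0$, we have $|B_w|\ge c(s)$ and $\|B_w\|_{C^m}\le C(s,m)$ on $K_s$.*

*(c) About $p_j$, put $a=a_j(w)$. After subtracting an affine function,*
$$\hat h_w=r\big[\theta\operatorname{Re}(ae^{i\theta})+V_w(r,\theta)\big],\qquad Z_w=a\zeta+P_w(g)\ \text{ for }y\ge0 .$$
*Both $V_w$ and $P_w$ are linear in $w$. The function $V_w$ is $2\pi$-periodic, and $|\partial_\theta^mV_w|+|\partial_\theta^m\partial_r(rV_w)|\le C(m)$ for $\delta_-\le r\le2r_1$. The function $P_w$ is holomorphic and bounded by $C$ on $|g|<1+c$, with $P_w(0)=0$.*

*(d) We have $|\partial_\theta Z_w|\ge c$ on $\{y\ge\frac12\}$ and on some whole segment $\{\theta=\theta_*,\ 0<r\le r_1\}$.*

*Proof.* (a) We use Hopf's index argument. Let $w\ne0$. If $a_j\ne0$, then near $p_j$ the Hessian of $\hat h$ is the real part of a quadratic differential with a simple pole. Its line field has index $\frac12$ there. If $a_j=0$, the index is at most $0$. All other singularities have negative index, and the indices sum to $2$. So every $a_j$ is nonzero and $B_w$ has no zeros. In particular each $a_j$ is injective, and the kernel of $L$ on $S^2$ consists of the linear functions.

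For existence, note that the period of $\ell_{a_j}$ is a linear function $T_j\cdot\nu$, with $T_j\perp p_j$ and $|T_j|=2\pi|a_j|$. Suppose $\sum_jT_j=0$. Then there is a closed $\mathbb R^3$-valued form $d\tau$ on $S^2\setminus\mathcal P$ equal to $T_j\,d\theta/2\pi$ near each $p_j$. Add to $\tau\cdot\nu$ cutoffs of the single-valued parts $rn\operatorname{Im}(a_je^{i\theta})$ of the $\ell_{a_j}$. The resulting function $h'$ has the required singularities, and $Lh'$ is a smooth function on $S^2$.

By the Fredholm alternative, three further linear conditions allow us to correct $h'$ to a solution. Hence $\dim\mathcal V\ge8-3-3=2$, and each $a_j$ is an isomorphism.

Give $\mathcal V$ an inner product invariant under the tetrahedral rotations. The map $a_j$ intertwines the rotation of order three about $p_j$ with a rotation of $\mathbb C$ of order three. So $a_j$ is a similarity. By symmetry its ratio does not depend on $j$, and we normalize the ratio to be $1$.

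(b), (c) Let $\mathsf m=\max_{K_{r_1/4}}|B_w|$. Since $T_j$ is a period of $B_w$, we have $1=|a_j|\le C\mathsf m$.

In any of the eight caps put $u=\hat h_w-\ell_a$, taking $a=0$ at the points $-p_j$. After subtracting an affine function, $|u|\le C\mathsf m$ on $r_1\le r<3r_1$. On this annulus $\mathcal L$ has analytic coefficients independent of $\delta$. So the Fourier coefficients of $u$ satisfy $|u_l(2r_1)|\le C\mathsf me^{-c|l|}$.

The coefficient $u_0$ is constant, and we subtract it. For $l\ne0$, the function $v_l=u_l/r$ is a multiple of $r^{|l|-1}$ on $[0,\delta]$ and solves
$$(\sigma r^2v_l')'=(l^2-1)\sigma'rv_l.$$
Thus $|v_l|$ is nondecreasing. Also $\sigma u_l'=l^2\int_0^rv_l\sigma'$. It follows that
$$|v_l|+|u_l'|\le C\mathsf me^{-c|l|}\qquad(0<r\le2r_1).$$
For $y\ge0$ we have $Z_w=a\zeta-ia+2\sum_{l\ge1}l\,v_l(\delta)g^{l-1}$. We remove its constant term by subtracting a linear function of $x$. This proves (c) and the upper bounds in (b), with an extra factor $\mathsf m$.

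Along any sequence $\delta\to0$, a subsequence of $B_w/\mathsf m$ converges smoothly on $S^2\setminus\pm\mathcal P$ to a nonzero tensor, which is locally $B_h$ for a solution $h$. A zero of the limit would be isolated and of negative index, so it would persist in the sequence. Hence $|B_w|\ge c(s)\mathsf m$ on $K_s$.

Suppose that $\mathsf m\to\infty$. Then $D^2\ell_a$ is negligible on $r=r_1$. So the line field of $D^2u$ has the same total index in the cap about $p_j$ as that of $B_w$, namely $\frac12$. This is impossible, because $u$ is a smooth solution there. Thus $c\le\mathsf m\le C$, and (b) and (c) follow.

(d) For $y\ge0$ we have $\partial_\theta Z_w=F(g):=a+igP_w'(g)$. These functions are uniformly bounded on a disc larger than the unit disc. They have no zeros in $|g|<1$, and $|F(0)|=1$. By Hurwitz's theorem, $|F|$ is uniformly bounded below on each compact subset of $|g|<1$. This covers $y\ge\frac12$.

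Put $Y(\theta)=e^{i\theta}F(e^{i\theta})$ and $\rho=\operatorname{Re}(Y'+iY)$. The real-analytic functions $\operatorname{Re}Y$ and $\rho$ have first Fourier coefficients of modulus $\frac12$ and $1$. So their product is not identically zero, and the same holds for limits of the family. By compactness there is $\theta_*\in[0,2\pi]$ with
$$|\operatorname{Re}Y(\theta_*)|\ge c,\qquad|\rho(\theta_*)|\ge c .$$
The bound on $F'$ and the preceding paragraph then give $|F|\ge c$ on the whole radius $[0,e^{i\theta_*}]$.

For $r\ge\delta$, use the notation of (2.1), and let $\alpha_0,v_0$ be the values at $r=\delta$. Then $\rho=\alpha_0+\alpha_0''$. The equation $(\sigma\alpha)_r=-\sigma'v_{\theta\theta}$, together with (3.2) and (c), gives
$$\alpha=\alpha_0+O(r),\qquad v=\tfrac\delta rv_0+\big(1-\tfrac\delta r\big)\alpha_0+O(r),$$
and likewise for $\theta$-derivatives. Hence
$$e^{i\theta}\partial_\theta Z_w=\tfrac\delta rY-i\big(1-\tfrac\delta r\big)\rho+O(r).$$
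At $\theta_*$ the main term is bounded away from zero: use its imaginary part if $\delta/r$ is small, and its real part otherwise. This proves (d) for $r\le r_2$, with $r_2$ small and fixed. For $r\ge r_2$, use (b). ∎

## 6. Bending a core

In this section Lemma 1(a) is applied with $U=\operatorname{int}K_{r_1}$, so its constants do not depend on $R$. We use it in the following form.

> **Extension.** Suppose that on each collar we are given a form $\beta(\theta)\,d\theta$, with $\beta$ and its derivatives uniformly $O(\epsilon)$. Then there is a function on $\Omega$ whose differential equals these forms on the collars, vanishes near the discs, and is $O(\epsilon)$ in every $C^m$ over $K_{r_1/2}$. It depends linearly on the data.

To see this, cut the forms off in $r_1<r<2r_1$. Then subtract the primitive of their exterior derivative given by Lemma 1(a).

Let $w_1,w_2$ be an orthonormal basis of $\mathcal V$. Extend the forms $\pm d\theta/R$ to the differential of a function $\varphi$, and put $w=\cos\varphi\,w_1+\sin\varphi\,w_2$. We choose the signs so that on each collar of type $j$,
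$$a_j(w(\theta))=z'(\theta),\qquad\text{where }\ z(\zeta)=z_0+iR\,e^{-i(\zeta/R+\varphi_0)}. \tag{6.1}$$
The phase $\varphi_0$ depends on the collar. The constant $z_0$ is arbitrary.

**Proposition 5.** *Suppose that on the strip $\{0\le y<1\}$ of each collar we are given a holomorphic $1$-form $\kappa$ that is real along $y=0$, with $|\kappa/d\zeta|\le\lambda$. Then there are a solution of $Lh=0$ on $\Omega\cap\{y<1\}$ and holomorphic functions $Z^\kappa$ on the strips $\{0<y<4\}$, depending affinely on $\kappa$, such that:*

1. *$Z_h=Z^\kappa+\kappa/dg+\mathrm{const}$ on each strip $\{0<y<1\}$.*
2. *$|Z^0-z(\zeta)-P_{w(\theta)}(g)|\le C/R$ and $|Z^\kappa-Z^0|\le C\lambda/R$.*
3. *If $\lambda+1/R\le c$, then $|B_h|$ is bounded above and below on $\Omega\cap\{y\le\frac12\}$ by positive constants, which may depend on $R$.*

*Proof.* **Step 1: an approximate solution.** On each collar, extended to $r\le2r_1$, put
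$$\hat h_*=r\big[\operatorname{Re}(z(\theta)e^{i\theta})+V_{w(\theta)}(r,\theta)\big].$$
Since $\mathcal L\hat h_w=0$ for each fixed $w$,
$$\mathcal L\hat h_*=\sigma'\big[\operatorname{Re}(z''e^{i\theta})+2(\partial_\theta V)_{w'}+V_{w''}\big].$$
The bracket and its $\theta$-derivatives are $O(1/R)$. Moreover, for any $\theta_0$ and $|\theta-\theta_0|\le2\pi$,
$$\hat h_*=\hat h_{w(\theta_0)}+\operatorname{Re}\big((z(\theta_0)-\theta_0z'(\theta_0))x\big)+rW. \tag{6.2}$$
Here $W$, $\partial_r(rW)$ and their $\theta$-derivatives are $O(1/R)$. For $r\ge r_1/2$, all derivatives of $W$ are $O(1/R)$.

Regard $B_w$, with variable $w$, as an $\mathbb R^3$-valued $1$-form on $\Omega$. Use a cutoff in $r_1<r<2r_1$ to replace it by $dX_{h_*}$ on the collars. The exterior derivative of the resulting form is supported over a compact subset of $U$ and is $O(1/R)$ in every $C^m$. Correct the form by Lemma 1(a) to a closed form $dX_0$, and put $h_0=X_0\cdot\nu$.

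Modulo linear functions, $h_0$ equals $h_*$ on each collar and an exact solution $h_w$ on each disc. Near any point $o$ over $K_{r_1/2}$, it equals $h_{w(o)}+O(1/R)$ in every $C^m$, again modulo linear functions. Thus $e_0=Lh_0$ has size at most $C$.

**Step 2: extending $\kappa$.** Write $\operatorname{Re}\kappa=dk$ and $k_0(\theta)=k(\theta,0)$. The function $k$ is harmonic, and $k_y=0$ on $y=0$. By reflection, its derivatives of every positive order are $O(\lambda)$ on $0\le y\le\frac34$.

Extend the forms $\delta p_j\,dk_0$ to the differential of a map $\tau:\Omega\to\mathbb R^3$. Define $h_1$ on $\{y<1\}$ by
$$h_1=\tau\cdot\nu+\mathbf 1_{y\ge0}\,\delta(k-k_0)\,\nu\cdot p_j .$$
Up to one affine function per collar, $\hat h_1$ equals $\delta k_0$ for $y\le0$ and $\delta k$ for $y\ge0$. The Neumann condition makes it $C^{1,1}$ across $y=0$.

Put $e_1=Lh_1$, extended by zero to $y\ge1$. On the collars $e_1^\sharp=\mathbf 1_{r\ge\delta}\,\sigma'\delta k_0''/r$. Over $K_{r_1/2}$ we have $e_1=O(\delta\lambda)$ in $C^3$, because $L$ annihilates linear functions. On the discs $e_1=0$. So $e_1$ has size at most $C\lambda$.

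**Step 3: correction.** Solve $Lh_2=-e_0-e_1$ by Lemma 3. Put
$$h=h_0+h_1+h_2,\qquad Z^\kappa=Z_{h_*+h_2}.$$
Then $Lh=0$ on $\{y<1\}$, so $h$ is smooth there. The function $Z^\kappa$ is holomorphic because $e_1=0$ for $y>0$. Item 1 follows from $2\,\partial(\delta k)/\partial x=\kappa/dg$. Item 2 follows from (6.2), Lemma 4(c) and Lemma 3.

**Step 4: no zeros.** Let $\epsilon=\lambda+1/R$. Over $K_{r_1}$ we have $|B_h-B_w|\le C\epsilon$, so $B_h\ne0$ there by Lemma 4(b). On each disc $w$ is constant, and the Rouché principle excludes zeros inside it.

Now take a point of a collar with angle $\theta_0$ and $y\le\frac12$. Freeze $w=w(\theta_0)$. Shifting $\theta_*$ by a multiple of $2\pi$, we may assume that the point lies in the rectangle
$$\theta_*\le\theta\le\theta_*+2\pi,\qquad e^{-1/2}\delta\le r\le r_1 .$$
On its boundary, $|\partial_\theta Z_w|\ge c$ by Lemma 4(b) and (d). Throughout the rectangle, $|\partial_\theta Z_h-\partial_\theta Z_w|\le C\epsilon$, by (2.1), (4.2), (6.2) and the formula for $h_1$. The Rouché principle again excludes zeros.

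Finally, fix $R$. On balls of a fixed size, $h$ is uniformly bounded modulo linear functions. So $B_h$ and its derivatives are bounded on $\{y\le\frac12\}$. If $\inf|B_h|=0$, then a sequence of deck translates converges, modulo linear functions, to a solution whose tensor $B$ has a zero. This limit satisfies the same comparisons with some $B_w$, $|w|=1$, which exclude a zero. ∎

## 7. Attaching the faces

A *face* is a copy of the universal cover $D_R$ of the complement in $\mathbb C$ of the open discs of radius $R$ centred at $10R\,\mathbb Z[i]$. It carries the flat metric and the projection $z:D_R\to\mathbb C$. It is also the universal cover of a torus minus a disc, so Lemma 1 applies to it.

For any prescribed $\varphi_0$, the formula for $z(\zeta)$ in (6.1) defines a conformal coordinate $\zeta=\theta+iy$, with $0\le y\le R$, along a boundary line of $D_R$. Here $z_0$ is the centre of the corresponding circle. These strips are disjoint, and $1\le|dz/d\zeta|\le e$ on them. Outside them we regard $y$ as larger than $R$. Norms on $D_R$ are taken on unit balls.

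**Lemma 6.** *Let $m\in\{0,1\}$. Let $f=d\eta$ be a complex $2$-form on $D_R$ that vanishes for $y<1$. There is a $(1,0)$-form $\kappa$, linear in $\eta$ and real along $\partial D_R$, with*
$$d\kappa=f,\qquad\|\kappa\|_{m+1,\gamma}\le C\big(R^\gamma\|\eta\|_{0,\gamma}+\|f\|_{m,\gamma}\big).$$

*Proof.* Dilate $D_R$ to $D_1$, keeping the coefficients of $1$-forms unchanged. The $C^{0,\gamma}$ norm of $\eta$ grows by a factor of at most $CR^\gamma$. We seek $\kappa=(i-*)(\operatorname{Im}\eta+dv)$ with $v$ real. The form $\kappa-\eta$ is closed, and $\kappa$ is real along the boundary, provided that
$$d*dv=-d(\operatorname{Re}\eta+*\operatorname{Im}\eta),\qquad dv=-\operatorname{Im}\eta\ \text{ along }\partial D_1 .$$

Extend the boundary form constantly in the normal direction, cut it off, and correct it by Lemma 1(a). This gives a function $v_0$ that satisfies the boundary condition, with $dv_0$ controlled in $C^{0,\gamma}$. It remains to solve $\Delta v_1=\operatorname{div}F$, $v_1|_{\partial D_1}=0$, with $\|v_1\|_{1,\gamma}\le C\|F\|_{0,\gamma}$.

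Split $F$ by a lifted partition of unity. Solve the Dirichlet problem for each piece in a slightly larger smooth domain, using the $C^{1,\gamma}$ theory of [GT, §8.11]. Cut off each solution outside the support of its piece. The sum solves the problem up to a bounded right-hand side. Remove this remainder by exhaustion, using as a barrier the lift of the solution of $-\Delta b=1$ with zero boundary values on the compact quotient. Local estimates give the $C^{1,\gamma}$ bound.

Back on $D_R$, we obtain $\sup|\kappa|\le CR^\gamma\|\eta\|_{0,\gamma}$. Interior estimates for $\bar\partial\kappa=f$ and Schwarz reflection complete the proof. ∎

### The surface and the equation

Start with one core. Attach a new face to each of its collars. Attach a new core to each unused boundary line of each face, and continue indefinitely. All collars attached to a given face must have the same type $j$.

To make an attachment, identify the two strips $\{0\le y\le4\}$ through $\zeta$, with the same constants in (6.1). The result $\Sigma$ is a union of simply connected pieces glued along strips in the pattern of a tree. It is noncompact and simply connected, hence diffeomorphic to $\mathbb R^2$.

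Let $\mathcal F^m$ be the Banach space of complex $2$-forms on the union of the faces that are supported in $\{1\le y\le R\}$ and have finite norm
$$\|f\|_{\mathcal F^m}=\sup_o\,(1+y(o))^2\,\|f\|_{C^{m,\gamma}(B_1(o))}.$$
A form $f=f_0\,d\theta\wedge dy$ in this space has the primitive $\eta=\big(\int_y^Rf_0\big)d\theta$, with $\|\eta\|_{0,\gamma}\le C\|f\|_{\mathcal F^0}$. Lemma 6 therefore gives a real-linear operator $f\mapsto\kappa=Tf$ with
$$d(Tf)=f,\qquad\|Tf\|_{m+1,\gamma}\le CR^{1/4}\|f\|_{\mathcal F^m}. \tag{7.1}$$

Let $\chi_R$ be a fixed cutoff function of $y/R$, equal to $1$ for $y\le R/2$ and to $0$ for $y\ge R$. On each face define
$$g_0=\chi_Re^{i\zeta},\qquad Z_0=z+\chi_RP_{w(\theta)}(e^{i\zeta}).$$
Since $P_w(0)=0$,
$$\bar\partial Z_0,\ \ \bar\partial g_0,\ \ dZ_0\wedge dg_0\ =\ O(e^{-y}/R)\quad\text{in every }C^m. \tag{7.2}$$
These forms vanish for $y\ge R$. Also
$$\partial_\zeta Z_0=a_j(w(\theta))\,e^{y/R}+i\chi_Re^{i\zeta}P'_{w(\theta)}(e^{i\zeta})+O(1/R).$$
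For $y$ larger than a fixed constant, the first term dominates. For the remaining $y\ge\frac12$, Lemma 4(d) applies. Hence
$$c\le|\partial Z_0|\le C\qquad\text{on }\{y\ge\tfrac12\}. \tag{7.3}$$

Let $f\in\mathcal F^1$ and $\kappa=Tf$, and write $\|\kappa\|=\|\kappa\|_{2,\gamma}$. The form $\kappa$ is holomorphic for $y<1$, so Proposition 5 applies to every core. Put $\psi=Z^\kappa-Z_0$. For $\|\kappa\|\le1$, item 2 of that proposition, (7.2) and interior estimates give
$$\|\psi\|_{C^3(\{1/2\le y\le3\})}\le C/R .$$
In the same norm, $\psi$ is Lipschitz in $\kappa$ with constant $C/R$.

Let $\chi(y)$ equal $1$ for $y\le2$ and $0$ for $y\ge3$. On the faces set
$$\dot Z=\chi\frac{\kappa}{dg_0},\qquad\dot g=-(1-\chi)\frac{\kappa}{\partial Z_0},\qquad Z=Z_0+\chi\psi+\dot Z,\qquad g=g_0+\dot g .$$
The quotients are ratios of $(1,0)$-forms. We have
$$d\dot Z\wedge dg_0=d(\chi\kappa),\qquad dZ_0\wedge d\dot g=d\big((1-\chi)\kappa\big)-d(\dot g\,\bar\partial Z_0).$$
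Therefore $dZ\wedge dg=f+E(\kappa)$, where
$$E(\kappa)=dZ_0\wedge dg_0-d(\dot g\,\bar\partial Z_0)+d(\chi\psi)\wedge dg+d\dot Z\wedge d\dot g .$$

For $y\le2$ we have $E=dZ^\kappa\wedge dg_0=0$. For $y\ge3$ only the first two terms remain, and these vanish for $y\ge R$. So for $\|\kappa\|,\|\kappa'\|\le1$,
$$\|E(\kappa)\|_{\mathcal F^1}\le C\big(R^{-1}+\|\kappa\|^2\big),$$
$$\|E(\kappa)-E(\kappa')\|_{\mathcal F^1}\le C\big(R^{-1}+\|\kappa\|+\|\kappa'\|\big)\|\kappa-\kappa'\| .$$

Take $C_0$ large, and then $R$ large. On the ball $\|f\|_{\mathcal F^1}\le C_0/R$, estimate (7.1) gives $\|Tf\|\le CC_0R^{-3/4}$. The map $f\mapsto-E(Tf)$ sends this ball to itself, with Lipschitz constant $O(R^{-1/2})$. Its fixed point satisfies
$$dZ\wedge dg=0,\qquad\|\kappa\|\le CR^{-3/4}. \tag{7.4}$$

### The immersion

On $\{y\ge\frac12\}$ we have $dZ=\partial Z_0+O(R^{-3/4})$ and $|g|\le e^{-1/2}+O(R^{-3/4})<1$. By (7.3) and (7.4), formula (3.3) is there the differential of a $\Phi$-minimal immersion. On the part $\{y\le\frac12\}$ of each core, $dX_h$ has the same property, by item 3 of Proposition 5. The two forms agree on $\{0<y<1\}$ by item 1.

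Since $\Sigma$ is simply connected, they integrate to a $\Phi$-minimal immersion $X:\Sigma\to\mathbb R^3$. It is smooth when $Z$ is used as the coordinate on the faces.

For fixed $R$, the induced metric is uniformly comparable to the lifted round metric on the cores and to the flat metric on the faces. So it is complete. The curvature is bounded, because $B_h^{-1}$ is bounded on the cores and $dg/dZ$ is bounded on the faces. The Gauss map is a local diffeomorphism on the part $\{y\le\frac12\}$ of each core, so $X$ is not flat.

## 8. Stability

Let $J=\operatorname{div}(A\nabla\,\cdot\,)+\operatorname{tr}(AS^2)$ be the Jacobi operator. If $b>0$ solves $Jb=0$ on a domain with outward conormal $\mathbf n$, integration by parts gives
$$\int A(\nabla f,\nabla f)-\operatorname{tr}(AS^2)f^2=\int b^2A\big(\nabla\tfrac fb,\nabla\tfrac fb\big)+\int_\partial f^2A(\nabla\log b,\mathbf n). \tag{8.1}$$
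We cut $\Sigma$ along all the lines $y=0$ and apply (8.1) to each piece.

On a face of type $j$, take the Jacobi field $\nu\cdot p_j$. The face is a graph on which $D^2\hat\Phi=\frac{\sigma(\delta)}\delta\mathrm{Id}$. So the first term on the right of (8.1) is $\frac{\sigma(\delta)}\delta$ times the Dirichlet integral of $\hat f=f/(\nu\cdot p_j)$ in the coordinate $Z$. This coordinate is holomorphic for $y\le2$ and uniformly locally bi-Lipschitz for $y\ge\frac12$. The term is therefore at least $cR^2\int_{D_R}|\nabla\hat f|^2$.

On a core, start with a function equal to $\nu\cdot p_j$ for $r\le r_1$ about each $p_j$, cut off in $r_1<r<2r_1$. Its image under $L$ has size at most $CR$. Correcting it by Lemma 3 gives a solution of $Lb=0$ with
$$\hat b=1+O(r),\qquad|\hat b_r|\le C\qquad\text{on the collars}.$$
This solution descends to $N$ and has positive boundary values. By (3.1) and the maximum principle, it is positive on $N$.

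Near each line $y=0$ the surface is parametrized by its Gauss map. By (2.2), the two boundary terms along the line add up to $-\sigma(\delta)\int(\hat b_r/\hat b)\hat f^2\,d\theta$. Consequently
$$\mathcal Q(f)\ge\sum_{\rm cores}\int_{y\le0}b^2A^c\big(\nabla\tfrac fb,\nabla\tfrac fb\big)+\sum_{\rm faces}\Big(cR^2\int_{D_R}|\nabla\hat f|^2-C\int_{\partial D_R}\hat f^2\,d\theta\Big).$$

Lemma 1(b), rescaled from $D_1$, gives
$$\int_{\partial D_R}\hat f^2\,d\theta\le CR\int_{D_R}|\nabla\hat f|^2 .$$
For large $R$, each face thus contributes at least $\frac c2R^2\int|\nabla\hat f|^2$. Fix such an $R$. Applying Lemma 1(b) once more, on the faces and on the truncated cores, yields (1.1) with a constant depending on $R$. This proves the first assertion of the Theorem.

## 9. Nearby integrands

Let $\mathcal E$ be the Banach space of maps $V:\Sigma\to\mathbb R^3$, modulo constants, with norm $\|dV\|_{1,\gamma}$. These maps may be unbounded. Since $J$ annihilates the components of $\nu$, the map $V\mapsto J(V\cdot\nu)$ is bounded from $\mathcal E$ to $C^{0,\gamma}(\Sigma)$.

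**Lemma 7.** *For large $R$, this map is onto.*

*Proof.* Identify a function $F$ supported in the faces with the $2$-form $\sigma(\delta)^{-1}(\nu\cdot p_j)F\,d\mathrm{vol}_\Sigma$. Then $J(\delta k\,\nu\cdot p_j)$ corresponds to $d*_Zdk$, where $*_Z$ is the Hodge star of the coordinate $Z$. Let $\chi_1(y)$ equal $1$ for $y\le\frac32$ and $0$ for $y\ge2$. On $\{y\le2\}$ the surface is parametrized by its Gauss map, and $J=|\det S|\,L$.

Let $f=d\eta$ be a real form on the faces, as in Lemma 6 with $m=0$. Solve $d\kappa=if$. Then $\operatorname{Re}\kappa=dk$ on each face, and $d*dk=f$.

Form $\tau$, $h_1$ and $e_1$ as in Step 2 of Proposition 5. Continue $h_1$ over each face as $\delta k\,\nu\cdot p_j$, adding linear functions successively along the tree so that the pieces agree. Solve $Lh_3=-e_1$ by Lemma 3, and put $u=h_1+\chi_1h_3$. Then $Ju$ corresponds to $f+f'$, where
$$\|f'\|_{\mathcal F^0}\le CR^{-3/4}\|\kappa\|_{1,\gamma}.$$
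Indeed, the cutoff error is $O(\|\kappa\|_{1,\gamma}/R)$ by (4.2). The only other error is $d(*_Z-*)dk$. The coefficient $*_Z-*$ is supported in $\{2\le y\le R\}$ and is $O(R^{-3/4}e^{-y})$ in $C^{1,\gamma}$, by (7.2) and (7.4).

Let $V'\in\mathcal E$ interpolate, on the strips $0\le y\le1$, between $\tau$ and $\delta kp_j$, each with its added constant. Then $u-V'\cdot\nu$ is bounded, and it lies in $C^{2,\gamma}$ by Schauder estimates. So $u=V\cdot\nu$ for some $V\in\mathcal E$.

For $f\in\mathcal F^0$, estimate (7.1) gives $\|f'\|_{\mathcal F^0}\le CR^{-1/2}\|f\|_{\mathcal F^0}$. By a Neumann series, the range contains every real element of $\mathcal F^0$.

Finally, split a general $F\in C^{0,\gamma}$ into a part supported in $\{y\le\frac32\}$ and a part supported in $\{y\ge1\}$. Solve for the first part by Lemma 3, and multiply the solution by $\chi_1$. The second part has a $C^{0,\gamma}$ primitive by Lemma 1(a), so the construction above applies to it. In both cases the remainder lies in $\mathcal F^0$, and hence in the range. ∎

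Let $H(\Phi',V)$ be the $\Phi'$-mean curvature of $X+V$. It depends only on $\Phi'$ and $dV$. It defines a $C^1$ map from a neighbourhood of $(\Phi,0)$ in $C^5(S^2)\times\mathcal E$ to $C^{0,\gamma}(\Sigma)$, whose derivative in $V$ at $(\Phi,0)$ is $-J(V\cdot\nu)$.

Graves's theorem [G] states that if a $C^1$ map between Banach spaces has surjective derivative at a point, then it sends every neighbourhood of that point onto a neighbourhood of its image. By Lemma 7, this applies to $(\Phi',V)\mapsto(\Phi',H(\Phi',V))$.

So every elliptic integrand $\Phi'$ close to $\Phi$ admits a $\Phi'$-minimal immersion $X+V$, with $\|dV\|_{1,\gamma}\to0$ as $\Phi'\to\Phi$. The immersion is smooth in graph coordinates, by elliptic regularity. Its metric, normal and shape operator are uniformly close to those of $X$. It is therefore complete and non-flat, has bounded curvature, and satisfies (1.1). Even real-analytic integrands approximate $\Phi$ in $C^5(S^2)$. This completes the proof of the Theorem. ∎
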